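\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\title{Sharp higher-order Cheeger inequalities for\\ Dirichlet eigenvalues, spectral gaps and partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\En}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ppart}{\varphi^{\mathrm{part}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
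\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\maketitle

\begin{abstract}
Li recently proved that every weighted graph has $k$ disjoint sets of
conductance $O(\sqrt{\lambda_k\log k})$, where $\lambda_k$ is the $k$th
eigenvalue of the normalized Laplacian. We strengthen this theorem in three
ways.
First, there are $k$ disjointly supported functions with Rayleigh quotients
$O(\lambda_k\log k)$. The factor $\log k$ can be replaced by $\log(s+1)$ if
$\lambda_{k+s}\ge C_0\lambda_k$, for an absolute constant $C_0$, or if the
graph has no $K_s$ minor. In particular, planar graphs have $k$ disjoint sets
of conductance $O(\sqrt{\lambda_k})$.
Second, for every $\ell\ge k$ there are $k$ disjoint sets of conductance
$O(\sqrt{\log k}+\ell-k)\,\lambda_k/\sqrt{\lambda_\ell}$. This is optimal
for every pair $2\le k\le\ell$.
Third, the vertex set has a partition into exactly $k$ parts of conductance
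$O(\sqrt{k\lambda_k})$, which is also optimal.
The main tool is a completion theorem. It passes from half of the required
sets to all of them and loses only a constant factor.
\end{abstract}

\section{Introduction}

Let $G=(V,w)$ be an undirected graph on $n$ vertices with nonnegative weights
and positive degrees $d_x=\sum_yw_{xy}$. Loops are allowed and count once in
the degree. Put
\[
 \ip fg=\sum_xd_xf(x)g(x),\qquad
 \En(f)=\sum_{\{x,y\}}w_{xy}(f(x)-f(y))^2=\ip{Lf}f,
\]
where $Lf(x)=d_x^{-1}\sum_yw_{xy}(f(x)-f(y))$. The eigenvalues
$0=\lambda_1\le\dots\le\lambda_n\le2$ of $L$ are those of the normalized
Laplacian. For $\Omega\subseteq V$, let
$\lambda_1(\Omega)\le\lambda_2(\Omega)\le\cdots$ be the \emph{Dirichlet
eigenvalues}, that is, the eigenvalues of the form $\En$ on the functions
vanishing outside $\Omega$. We set $\lambda_i(\Omega)=\infty$ for
$i>|\Omega|$, and $\lambda_i=\infty$ for $i>n$.

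The conductance of a nonempty set is $\varphi(S)=\cut(S)/\vol(S)$, where
$\cut(S)=\sum_{x\in S,\,y\notin S}w_{xy}$ and $\vol(S)=\sum_{x\in S}d_x$.
Minimizing over all families of $k$ disjoint nonempty sets, define
\[
 \varphi_k=\min\max_{i\le k}\varphi(S_i),\qquad
 \Lambda_k=\min\max_{i\le k}\lambda_1(S_i).
\]
Thus $\Lambda_k\le t$ means that there are $k$ nonzero, disjointly supported
functions with Rayleigh quotients $\En(f)/\norm f^2\le t$. Define $\ppart_k$
like $\varphi_k$, but require the sets to cover $V$. It is standard that
\begin{equation}\label{eq:standard}
 \lambda_k\le2\Lambda_k,\qquad \varphi_k\le\sqrt{2\Lambda_k}.
\end{equation}
The letters $C,c$ denote positive absolute constants that may change from line
to line. Numbered constants are absolute and fixed.

\subsection{Previous results}

\emph{Disjoint sets.} Lee, Oveis Gharan and Trevisan~\cite{LOT} proved
$\varphi_k\le Ck^2\sqrt{\lambda_k}$. They, and Louis, Raghavendra, Tetali and
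Vempala~\cite{LRTV}, found $ck$ disjoint sets of conductance
$O(\sqrt{\lambda_k\log k})$. Li~\cite{Li} recently proved
\begin{equation}\label{eq:Li}
 \varphi_k\le C\sqrt{\lambda_k\log(k+1)}.
\end{equation}
As reported in~\cite{Li}, Lau had earlier obtained the factor $(\log k)^{3/2}$
and has independently obtained \eqref{eq:Li}.

\emph{Disjoint functions.} Miclo~\cite{Miclo} conjectured that
$\Lambda_k/\lambda_k$ is bounded by a function of $k$. This was proved
in~\cite{LOT} with the bound $Ck^6$. An earlier paper of Li, described
in~\cite[Section~1]{Li}, obtains a weaker polylogarithmic form of
\eqref{eq:Li} by a method that also yields disjointly supported functions.
Inequality \eqref{eq:Li} itself gives no bound on $\Lambda_k/\lambda_k$.

\emph{Excluded minors.} For graphs with no $K_h$ minor, \cite{LOT} gives
$(1-\delta)k$ disjoint sets of conductance $O(h^2\delta^{-2}\sqrt{\lambda_k})$.
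Here $h^2$ is a padding parameter, which Conroy and Filtser~\cite{CF} reduced
to $O(\log h)$. To get exactly $k$ sets this way one must take $\delta$ of
order $1/k$.

\emph{Spectral gaps.} If
$\lambda_{(1+\delta)k}\ge C_\delta(\log k)^2\lambda_k$, then \cite{LOT} gives
$(1-O(\delta))k$ disjoint sets of conductance $O_\delta(\sqrt{\lambda_k})$.
Kwok, Lau, Lee, Oveis Gharan and Trevisan~\cite{KLLOT} proved
\begin{equation}\label{eq:KLLOT}
 \varphi_2\le C\ell\,\frac{\lambda_2}{\sqrt{\lambda_\ell}},\qquad
 \varphi_k\le C\ell k^6\frac{\lambda_k}{\sqrt{\lambda_\ell}}\quad(\ell>k).
\end{equation}
The factor $k^6$ comes from the bound on $\Lambda_k/\lambda_k$, and any better
bound on that ratio can replace it.

\emph{Partitions.} Adding the uncovered vertices to the set of largest volume
shows that $\ppart_k\le k\varphi_k$. So \eqref{eq:Li} gives
$\ppart_k\le Ck\sqrt{\lambda_k\log(k+1)}$. Some polynomial dependence on $k$
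is necessary~\cite{LRTV}. With a larger spectral index, Louis and
Makarychev~\cite{LM} proved
$\ppart_k\le C_\delta\sqrt{\lambda_{(1+\delta)k}\log k}$.

\subsection{New results}

Minors refer to the simple graph formed by the nonloop edges of positive weight.

\begin{theorem}\label{thm:A}
There are absolute constants $C,C_0$ with the following property. Let
$1\le k\le n$, and let $s\ge1$ be an integer satisfying at least one of these
conditions:
\begin{enumerate}
\item[(a)] $s=k$;
\item[(b)] $\lambda_{k+s}\ge C_0\lambda_k$;
\item[(c)] $G$ has no $K_s$ minor.
\end{enumerate}
Then
\[
 \Lambda_k\le C\lambda_k\log(s+1),\qquad\text{and hence}\qquad
 \varphi_k\le\sqrt{2C\lambda_k\log(s+1)}.
\]
\end{theorem}

Part (a) implies \eqref{eq:Li} and gives the optimal order, $\log k$, in
Miclo's conjecture. Parts (b) and (c) remove the dependence on $k$. For
example, $\Lambda_k=\Theta(\lambda_k)$ and $\varphi_k\le C\sqrt{\lambda_k}$
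for every weighted planar graph and every $k$. The same bounds hold in any
graph with $\lambda_{k+1}\ge C_0\lambda_k$. Part (c) also improves the factor
$\log h$ quoted above to $\sqrt{\log h}$, while producing all $k$ sets.

\begin{theorem}\label{thm:B}
For all $1\le k\le\ell\le n$ with $\lambda_\ell>0$,
\[
 \varphi_k\le C\Bigl(\sqrt{\log(k+1)}+\ell-k\Bigr)
                 \frac{\lambda_k}{\sqrt{\lambda_\ell}}.
\]
If $\lambda_\ell\ge C_0\lambda_k$, the term $\sqrt{\log(k+1)}$ can be omitted.
\end{theorem}

The case $\ell=k$ is \eqref{eq:Li}, and the case $k=2$ is the first inequality
in \eqref{eq:KLLOT}. In the second inequality, the factor $k^6$ can now be
deleted altogether. In addition,
$\varphi_k\le C\lambda_k/\sqrt{\lambda_{k+1}}$ whenever $k<n$ and
$\lambda_{k+1}\ge C_0\lambda_k>0$.

\begin{theorem}\label{thm:C}
For all $1\le k\le n$, we have $\ppart_k\le C\sqrt{k\lambda_k}$.
\end{theorem}

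Section~\ref{sec:sharp} shows that Theorem~\ref{thm:A}(a),(b),
Theorem~\ref{thm:B} and Theorem~\ref{thm:C} are optimal up to absolute
constants. For Theorem~\ref{thm:B} this holds for every pair $2\le k\le\ell$.
We do not claim that the dependence on $s$ in Theorem~\ref{thm:A}(c) is optimal.

\subsection{Method and credit}

Known rounding methods turn $r$ small eigenvalues into more than $r/2$ disjoint
sets with small first Dirichlet eigenvalue. If each of these sets also has a
small second eigenvalue, then each splits in two and we have $r$ sets.
Otherwise one of them has a large spectral gap. An obstacle problem on that set
produces a bounded function that we call an \emph{anchor}. The key fact is that
any number of anchors can be cut out of the graph simultaneously. Each anchor
uses up one eigenvalue, and the bound on the remaining eigenvalues grows by a
single factor of $400$, however many anchors there are. A longest sequence of
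anchors then leads to $k$ sets. This is the completion theorem of
Section~\ref{sec:completion}.

The idea of taking one or two sets from each cell, and of charging one linear
constraint to a cell that does not split, comes from Li~\cite{Li}.
Section~\ref{sec:fraction} uses the radial spectral embedding of~\cite{LOT}.
It also uses Gaussian rounding as in~\cite{LRTV}, smoothed in the spirit of the
buffers of~\cite{MMSV}. Other borrowed arguments are credited where they occur.
The upper bounds are proved in full. The one external result they need is a
padded decomposition theorem~\cite{AGGNT}, used only for Theorem~\ref{thm:A}(c).

\section{Preliminaries}

If $\lambda_k=0$, then $G$ has at least $k$ components and
$\Lambda_k=\varphi_k=\ppart_k=0$. From now on we assume
\[
 \lambda:=\lambda_k>0 .
\]
For $0<\theta\le\infty$, let $N_\Omega(\theta)=\#\{i:\lambda_i(\Omega)<\theta\}$.
By the min--max principle, $N_\Omega(\theta)$ is nondecreasing in $\Omega$. Put
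\[
 \varphi_*(\Omega)=\min_{\varnothing\ne S\subseteq\Omega}\varphi(S),\qquad
 \En_u(f)=\sum_{\{x,y\}}w_{xy}u(x)u(y)(f(x)-f(y))^2 .
\]
For vector-valued maps, $\En$, $\En_u$ and $\norm{\cdot}^2$ are summed over
coordinates, and $|\cdot|$ is the Euclidean norm. A \emph{ground state} of
$\Omega$ is a nonnegative unit eigenfunction for $\lambda_1(\Omega)$. One
exists because $\En(|f|)\le\En(f)$.

\begin{lemma}\label{lem:basic}
The following standard facts hold.
\begin{enumerate}
\item[(P1)] $\En(uf)=\En_u(f)+\ip{Lu}{uf^2}$ for all $u,f:V\to\R$.
\item[(P2)] If the sets $\Omega_i\subseteq D$ are disjoint, then
 $\sum_iN_{\Omega_i}(\theta)\le N_D(2\theta)$.
\item[(P3)] If $\lambda_2(\Omega)\le t<\infty$, then $\Omega$ contains two
 disjoint nonempty sets with $\lambda_1\le t$.
\item[(P4)] If $g\ge0$ is nonzero and supported in $\Omega$, then
 \[
  \varphi_*(\Omega)\le\frac{\sum_{\{x,y\}}w_{xy}|g(x)-g(y)|}{\sum_xd_xg(x)} .
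 \]
 Moreover, $\varphi_*(\Omega)\le\sqrt{2\lambda_1(\Omega)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (P1), sum the following identity over the edges:
\[
 (u_xf_x-u_yf_y)^2=u_xu_y(f_x-f_y)^2+(u_x-u_y)(u_xf_x^2-u_yf_y^2).
\]
For (P2), let $f_i$ be supported in $\Omega_i$. An edge meets at most two of
the sets, so $\En(\sum f_i)\le2\sum\En(f_i)$. Now apply min--max.

For (P3), take a second eigenfunction $f$ orthogonal to a ground state. If $f$
changes sign, use the supports of $f_+$ and $f_-$. Indeed,
$\En(f_+)\le\ip{Lf}{f_+}=\lambda_2(\Omega)\norm{f_+}^2$, and likewise for
$f_-$. Otherwise $f$ and the ground state have disjoint supports, and we use
those.

The first part of (P4) follows by integrating
$\cut(\{g>z\})\ge\varphi_*(\Omega)\vol(\{g>z\})$ over $z>0$. For the second,
let $g$ be the square of a ground state and apply Cauchy--Schwarz.
\end{proof}

Facts (P2) and (P4) give \eqref{eq:standard}.

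\section{The completion theorem}\label{sec:completion}

\begin{definition}
A function $u:V\to[0,1]$ is an \emph{anchor} if there is a linear functional
$\xi$ on $\R^V$ such that
\begin{equation}\label{eq:anchor}
 \En(uf)+16\lambda\norm{uf}^2\le2\En_u(f)\qquad\text{whenever }\xi(f)=0 .
\end{equation}
Its \emph{core} is the set $\{u\ge1/2\}$.
\end{definition}

\begin{lemma}[A gap produces an anchor]\label{lem:anchor}
Let $t\ge\lambda$, and suppose $\lambda_1(\Omega)\le t$ and
$\lambda_2(\Omega)\ge48t$. Then there is an anchor supported in $\Omega$ whose
core $S$ is nonempty and satisfies $\lambda_1(S)\le17t$.
\end{lemma}

\begin{proof}
Replace $\Omega$ by a component of $G[\Omega]$ with the smallest $\lambda_1$.
This preserves both hypotheses, so we may assume that $G[\Omega]$ is connected.
Let $\gamma$ be a ground state of $\Omega$. Let $u$ minimize
\[
 \En(u)-16t\norm u^2\qquad\text{subject to}\qquad0\le u\le\mathbf 1_\Omega .
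\]
A small multiple of $\gamma$ gives a negative value, so $u\not\equiv0$. At a
vertex $x\in\Omega$, the first-order conditions are
\begin{equation}\label{eq:KKT}
 Lu(x)\le16t\,u(x)\ \text{ if }u(x)>0,\qquad
 Lu(x)\ge16t\,u(x)\ \text{ if }u(x)<1 .
\end{equation}
If $u(x)=1$, then $Lu(x)\ge0$ because $u\le1$. Hence $Lu\ge0$ throughout
$\Omega$. So if $u$ vanishes at a vertex of $\Omega$, it vanishes at all
neighbors of that vertex. By connectivity, $u>0$ on $\Omega$.

\emph{The anchor inequality.} Put $\xi(f)=\ip{uf}\gamma$. By (P1) and
\eqref{eq:KKT}, $\En(uf)\le\En_u(f)+16t\norm{uf}^2$. If $\xi(f)=0$, then
$\En(uf)\ge48t\norm{uf}^2$. Therefore
\[
 \En(uf)+16t\norm{uf}^2\le2\bigl(\En(uf)-16t\norm{uf}^2\bigr)\le2\En_u(f).
\]
Since $t\ge\lambda$, this proves \eqref{eq:anchor}.

\emph{The core.} Put $v=1-u$. Then $0\le v\le1$, and $Lv\le0$ on $\Omega$. By
(P1),
\begin{equation}\label{eq:vgamma}
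 \En(v\gamma)=\En_v(\gamma)+\ip{Lv}{v\gamma^2}\le\En(\gamma)\le t .
\end{equation}
The function $v\gamma$ is supported in $\{0<u<1\}$. Write it as $uf$, with $f$
supported in the same set. Then (P1) and \eqref{eq:KKT} give
$\En(v\gamma)\ge\ip{Lu}{uf^2}\ge16t\norm{v\gamma}^2$. Thus
$\norm{v\gamma}\le1/4$.

Since $L\gamma=\lambda_1(\Omega)\gamma$ on $\Omega$, (P1) also gives, for every $g$,
\begin{equation}\label{eq:gst}
 \En(\gamma g)=\En_\gamma(g)+\lambda_1(\Omega)\norm{\gamma g}^2 .
\end{equation}
Taking $g=v$ and using \eqref{eq:vgamma}, we get $\En_\gamma(v)\le t$. Now take
$g=(1-2v)_+$, which is supported in the core. We have
$\En_\gamma(g)\le4\En_\gamma(v)\le4t$. Since $0\le1-g\le2v$, we also have
$\norm{\gamma g}\ge1-2\norm{v\gamma}\ge1/2$. By \eqref{eq:gst},
$\En(\gamma g)\le17t\norm{\gamma g}^2$.
\end{proof}

\begin{lemma}[Removing anchors]\label{lem:remove}
Let $0\le p<k$ and let $u_1,\dots,u_p$ be anchors. Put $U=(\sum_iu_i^2)^{1/2}$,
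and suppose $U^2\le5/4$ everywhere. Then the set $D=\{U<1/2\}$ satisfies
$\lambda_{k-p}(D)\le400\lambda$.
\end{lemma}

\begin{proof}
In the span of the first $k$ eigenfunctions of $L$, let $E$ be the common
kernel of the $p$ functionals belonging to the anchors. Then $\dim E\ge k-p$.
Let $f\in E$. Since $\sum_iu_i(x)u_i(y)\le U(x)U(y)\le5/4$, summing
\eqref{eq:anchor} gives
\begin{equation}\label{eq:sumanchor}
 \sum_i\En(u_if)+16\lambda\norm{Uf}^2\le\tfrac52\En(f)\le\tfrac52\lambda\norm f^2 .
\end{equation}
Define the linear map $Tf=(1-2U)_+f$. The function $Tf$ is supported in $D$.
Pointwise, $|f-Tf|\le2U|f|$. So \eqref{eq:sumanchor} gives
\[
 \norm{Tf}\ge\bigl(1-\sqrt{5/8}\bigr)\norm f .
\]
In particular, $T$ is injective on $E$.

The function $U|f|$ is the pointwise Euclidean norm of $(u_1f,\dots,u_pf)$.
Hence $\En(U|f|)\le\sum_i\En(u_if)\le\frac52\lambda\norm f^2$. For $b\ge0$ put
$\sigma(a,b)=\sgn(a)(|a|-b)_+$. This function is $1$-Lipschitz in each
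variable, and $Tf=\sigma(f,2U|f|)$. By Minkowski's inequality,
\[
 \sqrt{\En(Tf)}\le\sqrt{\En(f)}+2\sqrt{\En(U|f|)}
 \le(1+\sqrt{10})\sqrt\lambda\,\norm f .
\]
Finally, $1+\sqrt{10}<4.17<20(1-\sqrt{5/8})$. So
$\En(Tf)\le400\lambda\norm{Tf}^2$ for all $f\in E$, and min--max finishes the
proof.
\end{proof}

\begin{theorem}[Completion]\label{thm:completion}
Let $\cA_1\subseteq\dots\subseteq\cA_k$ be families of nonempty subsets of $V$
with the following property.
\begin{quote}
Let $0\le p<k$ and $r=k-p$. Let $S_1,\dots,S_p,D$ be disjoint sets with
$S_i\in\cA_i$ and $\lambda_r(D)\le400\lambda$. Then there are a number
$t\ge\lambda$ and at least $r/2$ disjoint sets $\Omega\subseteq D$ such that
$\lambda_1(\Omega)\le t$, and every $S\subseteq\Omega$ with
$\lambda_1(S)\le48t$ belongs to $\cA_{p+1}$.
\end{quote}
Then there are disjoint sets $S_1,\dots,S_k$ with $S_i\in\cA_i$.
\end{theorem}

\begin{proof}
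Consider sequences of anchors $u_1,\dots,u_p$, with $0\le p\le k$, such that
$\sum_iu_i^2\le5/4$, the cores $S_i$ are disjoint, and $S_i\in\cA_i$. The empty
sequence qualifies. Choose a longest one. If $p=k$, we are done.

Otherwise put $r=k-p$ and $D=\{\sum_iu_i^2<1/4\}$. This set is disjoint from
the cores, and $\lambda_r(D)\le400\lambda$ by Lemma~\ref{lem:remove}. Take the
number $t$ and the sets $\Omega$ supplied by the hypothesis.

Suppose one of these sets has $\lambda_2(\Omega)\ge48t$. Lemma~\ref{lem:anchor}
gives an anchor $u_{p+1}$ supported in $D$ whose core belongs to $\cA_{p+1}$.
The new sum of squares is at most $1/4+1$ on $D$ and is unchanged elsewhere.
This contradicts the maximality of $p$.

So every $\Omega$ has $\lambda_2(\Omega)<48t$. By (P3), each contains two
disjoint members of $\cA_{p+1}$. This gives at least $r$ disjoint members of
$\cA_{p+1}$ inside $D$. Take $r$ of them as $S_{p+1},\dots,S_k$.
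\end{proof}

\section{Finding a constant fraction of the sets}\label{sec:fraction}

Fix $\eps=10^{-6}$ and $\eta=1/10$. This section proves the following input to
the completion theorem.

\begin{proposition}\label{prop:fraction}
There is an absolute constant $C_1\ge2$ with the following property. Let
$r\ge1$ and $\lambda_r(D)\le\mu$, where $\mu=400\lambda$. Then $D$ contains at
least $0.8r$ disjoint nonempty sets with $\lambda_1\le t$, where we may take
\begin{enumerate}
\item[(a)] $t=C_1\lambda\log(r+1)$ in all cases;
\item[(b)] $t=C_1\lambda$ if $N_D(\mu/\eps)\le(1+\eps)r$;
\item[(c)] $t=C_1\lambda\log(h+1)$ if $G$ has no $K_h$ minor.
\end{enumerate}
\end{proposition}

\subsection{The embedding}

Let $F:V\to\R^r$ have as coordinates the first $r$ orthonormal Dirichlet
eigenfunctions of $D$. Put $\rho=|F|$ and $X=\{\rho>0\}\subseteq D$. Put
$a_x=F(x)/\rho(x)$ for $x\in X$, and $a_x=0$ otherwise. Give each vertex the
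\emph{mass} $m(x)=d_x\rho(x)^2$. Orthonormality gives
$\sum_xm(x)a_xa_x^T=I_r$ and $m(X)=r$. Expanding $|F(x)-F(y)|^2$ gives
\begin{equation}\label{eq:polar}
 \En(\rho)+\En_\rho(a)=\En(F)\le r\mu .
\end{equation}

We use two pseudometrics on $X$. The first is
\[
 \delta(x,y)=\sqrt{1-(a_x\cdot a_y)^2}
 =\tfrac1{\sqrt2}\,|a_x\otimes a_x-a_y\otimes a_y| .
\]
The second, $\dist$, is the shortest-path distance in $G[X]$ when the edge $xy$
has length $|a_x-a_y|$. It is infinite between components. We have
$\delta(x,y)\le|a_x-a_y|\le\dist(x,y)$. For every $x\in X$,
\begin{equation}\label{eq:isotropy}
 \sum_{y\in X}m(y)\bigl(1-\delta(x,y)^2\bigr)=1 .
\end{equation}
Consequently,
\begin{equation}\label{eq:ball}
 m\{y\in X:\delta(x,y)\le z\}\le\frac1{1-z^2}\qquad(0\le z<1).
\end{equation}

For $M\ge1$, an \emph{$M$-separation} is a family $\mathcal B$ of nonempty
subsets of $X$ such that
\[
 m(B)\le M\quad(B\in\mathcal B),\qquad
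 \dist(B,B')\ge\eta\quad(B\ne B'),\qquad
 \sum_{B\in\mathcal B}m(B)\ge0.95r .
\]
We show that an $M$-separation yields $0.8r$ sets with
$\lambda_1\le C\mu\log(M+1)$. We then construct separations for the three cases.

\subsection{Gaussian rounding}

\begin{lemma}\label{lem:gauss}
For $M\ge1$ there are an integer $q$ and a random map $\chi$ from the unit
sphere of $\R^r$ to $[0,1]^q$ with the following properties. Each $\chi(a)$
has at most one nonzero coordinate, and for all unit vectors $a,b$:
\begin{enumerate}
\item[(i)] $\Prob[\chi_i(a)=1\text{ for some }i]\ge0.98$;
\item[(ii)] $\Prob[\chi_i(a)=\chi_i(b)=1\text{ for some }i]\le1/(100M)$
 if $|a-b|>\eta$;
\item[(iii)] $\Ex|\chi(a)-\chi(b)|^2\le C\log(M+1)\,|a-b|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By adding a coordinate, we may assume $r\ge2$. Put $\kappa=\eta^2/8$ and
$q=\max\{q_0,\lceil(300M)^{1/\kappa}\rceil\}$, where $q_0$ is a large absolute
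integer. Put $\beta=100\sqrt{2\log q}$, so that $\beta^2\le C\log(M+1)$. Let
$g_1,\dots,g_q$ be independent standard Gaussian vectors. Define
\[
 Z_i(a)=g_i\cdot a,\qquad
 \chi_i(a)=\min\Bigl\{1,\ \beta\bigl(Z_i(a)-\max_{j\ne i}Z_j(a)\bigr)_+\Bigr\}.
\]
Write $Z_*(a)=\max_iZ_i(a)$, and let $\Phi$ be the standard normal distribution
function.

(i) The probability equals
\[
 q\int_\R\Phi'(z+1/\beta)\,\Phi(z)^{q-1}\,dz
 =\Ex\exp\Bigl(-\frac{Z_*(a)}\beta-\frac1{2\beta^2}\Bigr).
\]
By Jensen's inequality and $\Ex Z_*(a)\le\sqrt{2\log q}$, this is at least $0.98$.

(ii) Put $z=\sqrt{2(1-\kappa)\log q}$. The event implies that $Z_*(a)<z$, or
$Z_*(b)<z$, or $g_i\cdot(a+b)\ge2z$ for some $i$. The bound
$1-\Phi(z)\ge ce^{-z^2/2}/z$, valid for $z\ge1$, gives
\[
 \Prob[Z_*(a)<z]\le\exp\bigl(-cq^\kappa/\sqrt{\log q}\bigr)\le q^{-\kappa}
\]
when $q_0$ is large. The same holds for $b$. Since $|a+b|^2\le4(1-2\kappa)$,
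the third event has probability at most
$q\cdot q^{-(1-\kappa)/(1-2\kappa)}\le q^{-\kappa}$. The total is at most
$3q^{-\kappa}\le1/(100M)$.

(iii) Join $a$ to $b$ by a unit-speed great-circle arc $a(\tau)$ of length
$\alpha\le\frac\pi2|a-b|$. The path $\tau\mapsto\chi(a(\tau))$ is Lipschitz.
Fix $\tau$. Almost surely the derivative at $\tau$ exists, and its norm is at
most $\beta|(g_i-g_j)\cdot a'(\tau)|$. Here $i,j$ index the two largest
coordinates of $Z(a(\tau))$. Since $a'(\tau)\perp a(\tau)$, the vector
$(g_l\cdot a'(\tau))_l$ is a standard Gaussian independent of $Z(a(\tau))$,
and hence of $i,j$. So the expected squared norm of the derivative is at most
$2\beta^2$. Cauchy--Schwarz and Fubini give
$\Ex|\chi(a)-\chi(b)|^2\le2\beta^2\alpha^2\le5\beta^2|a-b|^2$.
\end{proof}

\begin{lemma}\label{lem:round}
If there is an $M$-separation, then $X$ contains at least $0.8r$ disjoint
nonempty sets with $\lambda_1\le C\mu\log(M+1)$.
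\end{lemma}

\begin{proof}
For $B\in\mathcal B$ and $x\in X$, put $\psi_B(x)=(1-20\dist(x,B))_+$. These
functions have disjoint supports. With $\chi$ from Lemma~\ref{lem:gauss}, put
$b_{B,i}(x)=\psi_B(x)\chi_i(a_x)$ on $X$, and $b_{B,i}=0$ off $X$. The
functions $f_{B,i}=\rho\,b_{B,i}$ have disjoint supports.

\emph{Energy.} Regard $\psi$ and $b$ as vector-valued maps. The values of
$\psi$, $\chi$ and $b$ have norm at most one. On an edge $xy$ of $G[X]$,
\[
 |b(x)-b(y)|\le|\psi(x)-\psi(y)|+|\chi(a_x)-\chi(a_y)|,\qquad
 |\psi(x)-\psi(y)|^2\le800|a_x-a_y|^2 .
\]
On every edge of $G$,
\[
 |\rho(x)b(x)-\rho(y)b(y)|\le|\rho(x)-\rho(y)|+\sqrt{\rho(x)\rho(y)}\,|b(x)-b(y)| .
\]
By (iii) and \eqref{eq:polar},
\begin{equation}\label{eq:roundenergy}
 \Ex\sum_{B,i}\En(f_{B,i})\le Ar\mu,\qquad\text{where }A=C\log(M+1).
\end{equation}

\emph{Mass.} Put $B_i=\{x\in B:\chi_i(a_x)=1\}$, so that
$\norm{f_{B,i}}^2\ge m(B_i)$. For $x\in B_i$, put
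$W_x=m\{y\in B_i:|a_x-a_y|>\eta\}$. Put $W_x=0$ if $x\in B$ lies in no $B_i$.
By (ii), $\Ex W_x\le0.01$. If $x\in B_i$, then \eqref{eq:ball} gives
$m(B_i)\le1/0.99+W_x$. Hence $\min\{1,1/m(B_i)\}\ge0.99-W_x$, and so
\[
 \min\{1,m(B_i)\}\ge\sum_{x\in B_i}m(x)(0.99-W_x).
\]
Summing and using (i), we obtain
\begin{equation}\label{eq:roundmass}
 \Ex\sum_{B,i}\min\{1,\norm{f_{B,i}}^2\}\ge0.95r\,(0.99\cdot0.98-0.01)\ge0.9r .
\end{equation}

Put $t=10A\mu$. The number of nonzero functions $f_{B,i}$ with Rayleigh
quotient at most $t$ is at least
\[
 \sum_{B,i}\Bigl(\min\{1,\norm{f_{B,i}}^2\}-\En(f_{B,i})/t\Bigr).
\]
By \eqref{eq:roundenergy} and \eqref{eq:roundmass}, this sum has expectation at
least $0.8r$. Choose an outcome where it is at least $0.8r$, and take the
supports of these functions.
\end{proof}

\subsection{A separation from a spectral gap}

\begin{lemma}\label{lem:gap}
If $N_D(\mu/\eps)\le(1+\eps)r$, then there is a $2$-separation.
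\end{lemma}

\begin{proof}
Consider $H(x)=\rho(x)\,a_x\otimes a_x$, with coordinate functions $H_j$. It is
supported in $D$ and $\norm H^2=r$. By \eqref{eq:polar},
\[
 \En(H)=\En(\rho)+\En_\rho(a\otimes a)\le\En(\rho)+2\En_\rho(a)\le2r\mu .
\]
On functions supported in $D$, define the positive semidefinite operator
$Kf=\sum_j\ip f{H_j}H_j$. Let $P$ be the orthogonal projection onto the
Dirichlet eigenfunctions of $D$ with eigenvalue below $\mu/\eps$. Then
\[
 \tr(PK)=\sum_j\norm{PH_j}^2\ge r-\frac\eps\mu\En(H)\ge(1-2\eps)r .
\]
By Cauchy--Schwarz, $\tr K^2\ge(\tr PK)^2/\rank P\ge(1-5\eps)r$. On the other
hand,
\[
 \tr K^2=\sum_{x,y}d_xd_y\bigl(H(x)\cdot H(y)\bigr)^2
 =\sum_{x,y\in X}m(x)m(y)\bigl(1-\delta(x,y)^2\bigr)^2 .
\]
Together with \eqref{eq:isotropy}, this gives
\[
 \sum_{x\in X}m(x)e(x)\le5\eps r,\qquad\text{where}\quad
 e(x)=\sum_{y\in X}m(y)\bigl(1-\delta(x,y)^2\bigr)\delta(x,y)^2 .
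\]
Call $x$ \emph{good} if $e(x)\le10^{-4}$. By Markov's inequality, the good
vertices have total mass at least $0.95r$. For good $x$, \eqref{eq:isotropy} gives
\[
 m\{y:\delta(x,y)\le0.1\}\ge1-100e(x)\ge0.99 .
\]

No two good vertices satisfy $0.2<\delta(x,y)\le0.5$. Otherwise their
$\delta$-balls of radius $0.1$ would be disjoint and would lie in one ball of
radius $0.6$. By \eqref{eq:ball}, that ball has mass at most $1/0.64<1.98$, a
contradiction.

It follows that $\delta(x,y)\le0.2$ is an equivalence relation on the good
vertices. Different classes are at $\delta$-distance more than $0.5$. By
\eqref{eq:ball}, each class has mass at most $2$. The classes form a
$2$-separation.
\end{proof}

\subsection{A separation from an excluded minor}

We use the following consequence of~\cite[Theorem~3]{AGGNT}.
\begin{quote}
\emph{Let a finite graph with no $K_h$ minor have nonnegative edge lengths, and
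let $R>0$. There is a random partition of its vertices into parts of diameter
at most $R$, measured in the shortest-path distance of the whole graph, with
the following property. For each vertex $x$ and each $z\ge0$, the closed ball
of radius $z$ about $x$ meets more than one part with probability at most
$Chz/R$.}
\end{quote}
Edges of length zero are handled by contracting them, and components are
treated separately. The last step of the next proof builds a clique minor from
random paths, an idea used in~\cite{BLR,KL}.

\begin{lemma}\label{lem:minor}
If $G$ has no $K_h$ minor, then there is an $M$-separation with $M\le Ch^{12}$.
\end{lemma}

\begin{proof}
Put $J=h^2$ and $R=Ch^3$, with $C$ sufficiently large. Put
\[
 Q=1+R/\eta,\qquad M_0=80JQ,\qquad M=2h^4QM_0 .
\]
A path of length at most $R$ in $G[X]$ has a \emph{net}: a set of at most $Q$
of its vertices such that every vertex of the path is within $\dist$ at most
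$\eta$ of one of them. It is found greedily along the path.

\emph{Construction.} Start with $X_0=X$ and perform rounds $i=1,\dots,J$. In
round $i$, apply the quoted theorem to $G[X_{i-1}]$. Call a vertex
\emph{$i$-unpadded} if its closed $\eta$-ball in $G[X_{i-1}]$ meets more than
one part. By averaging and the choice of $R$, we can fix a partition
$\mathcal P_i$ whose $i$-unpadded vertices have total mass at most $r/(40J)$.

Choose a root in each part. For each $x\in X_{i-1}$, fix a path $P_i(x)$ in
$G[X_{i-1}]$, of length at most $R$, from $x$ to the root of its part. Define
\[
 H_i=\bigl\{z\in X:\ m\{x\in X_{i-1}:\dist(z,P_i(x))\le\eta\}>M_0\bigr\},
 \qquad X_i=X_{i-1}\setminus H_i .
\]
Here $\dist$ still denotes distance in $G[X]$.

\emph{Little mass is lost.} Let $H_i^+=\{y\in X:\dist(y,H_i)\le\eta\}$.
Consider the pairs $(x,y)\in X_{i-1}\times X$ with $\dist(y,P_i(x))\le2\eta$.
For a fixed $y\in H_i^+$, the possible $x$ have mass more than $M_0$. For a
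fixed $x$, the possible $y$ lie in at most $Q$ balls of radius $3\eta$, so by
\eqref{eq:ball} they have mass at most $2Q$. Double counting gives
\[
 m(H_i^+)\le2Qr/M_0=r/(40J).
\]
Call a vertex of $X$ \emph{safe} if it lies in no $H_i^+$ and is unpadded in no
round. The safe vertices lie in $X_J$ and have total mass at least $0.95r$.
Put two safe vertices in the same class if they share a part of $\mathcal P_i$
for every $i$. Let $\mathcal B$ be the family of classes.

\emph{The classes are separated.} Let $x,y$ be safe with $\dist(x,y)\le\eta$.
A shortest path between them avoids every $H_i$, because $x\notin H_i^+$. So
this path lies in every $G[X_{i-1}]$. Since $x$ is never unpadded, $x$ and $y$
are in the same class.

\emph{The classes are light.} Suppose a class $B$ has $m(B)>M$. Let $x,x'$ be
independent random vertices of $B$, chosen proportionally to mass, and let
$i<i'$. Condition on $x'$. The path $P_{i'}(x')$ avoids $H_i$, and hence so
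does its net. If $P_i(x)$ meets $P_{i'}(x')$, then it passes within $\eta$ of a
net point. Therefore
\begin{equation}\label{eq:meet}
 \Prob[P_i(x)\cap P_{i'}(x')\ne\varnothing]\le\frac{QM_0}{m(B)}<\frac1{2h^4}.
\end{equation}
Assign distinct rounds $i(\alpha)$ and $i(\{\alpha,\beta\})$ to the vertices
and edges of $K_h$. For each ordered pair $\alpha\ne\beta$, choose an
independent random terminal $x_{\alpha\beta}\in B$ as above. Put
\[
 Y_\alpha=\bigcup_{\beta\ne\alpha}P_{i(\alpha)}(x_{\alpha\beta}),\qquad
 W_{\{\alpha,\beta\}}=P_{i(\{\alpha,\beta\})}(x_{\alpha\beta})\cup
                      P_{i(\{\alpha,\beta\})}(x_{\beta\alpha}).
\]
Each of these sets is connected, because all vertices of $B$ have the same root
in any given round. There are fewer than $2h^2$ paths in total. By
\eqref{eq:meet} and a union bound, there is an outcome in which any two of them
with different rounds and different terminal labels are disjoint.

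In this outcome the sets $Y_\alpha$ are pairwise disjoint, and so are the sets
$W_{\{\alpha,\beta\}}$. Moreover, $W_{\{\alpha,\beta\}}$ meets $Y_\alpha$ and
$Y_\beta$ but no other set $Y$. Hence it contains a path from $Y_\alpha$ to
$Y_\beta$ whose interior avoids all the sets $Y$. These paths and the sets
$Y_\alpha$ form a $K_h$ minor, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fraction}]
Apply Lemma~\ref{lem:round}. For (a), use the $r$-separation $\{X\}$. For (b)
use Lemma~\ref{lem:gap}, and for (c) use Lemma~\ref{lem:minor}.
\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:A}

Fix an integer $C_0\ge\max\{800/\eps,\,100C_1\}$.

\emph{Cases (a) and (c).} Put $t=C_1\lambda\log(s+1)\ge\lambda$, and let every
$\cA_i$ be the family $\{S:\lambda_1(S)\le48t\}$.
Proposition~\ref{prop:fraction}(a) or (c) verifies the hypothesis of
Theorem~\ref{thm:completion}. Hence $\Lambda_k\le48t$.

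\emph{Case (b).} Put $\theta=\lambda_{k+s}/2$, which may be infinite. Then
$\theta\ge\mu/\eps$ and $\theta>48C_1\lambda$. We first record a counting
bound. Suppose $S_1,\dots,S_p,D$ are disjoint, $\lambda_1(S_i)<\theta$ for all
$i$, and $r=k-p$. Then (P2) gives $p+N_D(\theta)\le N_V(\lambda_{k+s})<k+s$.
Thus
\begin{equation}\label{eq:count}
 N_D(\mu/\eps)\le N_D(\theta)\le r+s .
\end{equation}
For $1\le r\le k$ and $1\le i\le k$, define
\[
 t_r=\begin{cases}C_1\lambda&\text{if }\eps r\ge s,\\
                  C_1\lambda\log(s/\eps+1)&\text{if }\eps r<s,\end{cases}
 \qquad
 \cA_i=\{S:\lambda_1(S)\le48t_{k-i+1}\}.
\]
These families increase with $i$. We check the hypothesis of
Theorem~\ref{thm:completion} with $t=t_r$. If $\eps r<s$, it follows from
Proposition~\ref{prop:fraction}(a). If $\eps r\ge s$, then every $S_i$ with
$i\le p$ has $\lambda_1(S_i)\le48C_1\lambda<\theta$. So \eqref{eq:count} gives
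$N_D(\mu/\eps)\le(1+\eps)r$, and Proposition~\ref{prop:fraction}(b) applies.
We conclude that
$\Lambda_k\le48C_1\lambda\log(s/\eps+1)\le C\lambda\log(s+1)$.

In all three cases, the bound on $\varphi_k$ follows from \eqref{eq:standard}.
\qed

\section{Proof of Theorem~\ref{thm:B}}

We need a Dirichlet version of the improved Cheeger inequality. The proof is
the step-function argument of~\cite{KLLOT}.

\begin{lemma}\label{lem:improved}
Let $\Omega\ne\varnothing$ and $0<\theta\le2$. If $N_\Omega(\theta)\le j$ for
an integer $j\ge1$, then $\varphi_*(\Omega)\le30j\lambda_1(\Omega)/\sqrt\theta$.
\end{lemma}

\begin{proof}
Let $f$ be a ground state and $\nu=\lambda_1(\Omega)$. By (P4), we may assume
$\nu>0$. Put $\alpha=2\nu/(j\theta)$. Choose thresholds $0=z_0<z_1<\cdots$
successively, and put $f_i=(\min\{f-z_{i-1},\,z_i-f\})_+$. Here $z_i$ is
increased continuously from $z_{i-1}$ until $\norm{f_i}^2=\alpha$ or
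$z_i=\max f$. The process stops when $\max f$ is reached.

The functions $f_i$ have disjoint supports in $\Omega$. Also
$\sum_i|f_i(x)-f_i(y)|\le|f(x)-f(y)|$, so $\sum_i\En(f_i)\le\nu$. Consider
those with $\norm{f_i}^2=\alpha$. By (P2), at most $j$ of them have
$\En(f_i)<\alpha\theta/2$. At most $2\nu/(\alpha\theta)=j$ of them have
$\En(f_i)\ge\alpha\theta/2$. So the process stops after at most $2j+1\le3j$ steps.

Put $\psi(z)=\min_i|z-z_i|$ and $\Psi(z)=\int_0^z\psi$. Then
$\norm{\psi\circ f}^2\le3j\alpha=6\nu/\theta$. For $z\le\max f$, the thresholds
divide $[0,z]$ into at most $3j$ intervals. An interval of length $b$
contributes at least $b^2/4$ to $\Psi(z)$. By Cauchy--Schwarz,
$\Psi(z)\ge z^2/(12j)$. Hence $\sum_xd_x\Psi(f(x))\ge1/(12j)$.

Since $\psi$ is $1$-Lipschitz,
$|\Psi(z)-\Psi(z')|\le\frac12|z-z'|\,(\psi(z)+\psi(z')+|z-z'|)$. By
Cauchy--Schwarz and $\theta\le2$,
\[
 \sum_{\{x,y\}}w_{xy}|\Psi(f(x))-\Psi(f(y))|
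 \le\frac12\sqrt{2\nu}\,\norm{\psi\circ f}+\frac\nu2\le\frac{5\nu}{2\sqrt\theta}.
\]
Now apply (P4) to $\Psi\circ f$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
If $\lambda_\ell<C_0\lambda$, the claim follows from Theorem~\ref{thm:A}(a).
So assume $\lambda_\ell\ge C_0\lambda$, and put $s=\ell-k\ge1$. We must show
that $\varphi_k\le Cs\lambda/\sqrt{\lambda_\ell}$. Put $C_2=C_1/\eps$.

If $\lambda_\ell\le100C_2s\lambda$, then Theorem~\ref{thm:A}(b) gives
$\varphi_k\le C\sqrt{s\lambda}\le Cs\lambda/\sqrt{\lambda_\ell}$.

Otherwise $\theta:=\lambda_\ell/2>50C_2s\lambda$. We apply
Theorem~\ref{thm:completion} with every $\cA_i$ equal to
\[
 \cA=\bigl\{S\ne\varnothing:\ \lambda_1(S)<\theta,\ \
       \varphi_*(S)\le C_3s\lambda/\sqrt{\lambda_\ell}\bigr\},
 \qquad C_3=30\cdot48\cdot16\,C_2 .
\]
Let $S_1,\dots,S_p,D$ and $r$ be as in its hypothesis. Then \eqref{eq:count}
holds. Put $t=C_2\lambda\min\{r,s\}$. The set $D$ contains at least $0.8r$
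disjoint sets $\Omega$ with $\lambda_1(\Omega)\le t$. If $\eps r\ge s$, this
follows from \eqref{eq:count} and Proposition~\ref{prop:fraction}(b). If
$\eps r<s$, it follows from Proposition~\ref{prop:fraction}(a), because
$\log(r+1)\le r\le\min\{r,s\}/\eps$.

By (P2) and \eqref{eq:count}, $\sum_\Omega N_\Omega(\theta/2)\le r+s$. So at
most $r/4$ of these sets have $N_\Omega(\theta/2)>4(r+s)/r$. Discard them. At
least $r/2$ sets remain, and each satisfies
\[
 N_\Omega(\theta/2)\le j:=\lfloor4(r+s)/r\rfloor .
\]
Note that $j\min\{r,s\}\le8s$. Let $S$ be a subset of a remaining $\Omega$ with
$\lambda_1(S)\le48t$. Then $\lambda_1(S)<\theta$ and $N_S(\theta/2)\le j$. By
Lemma~\ref{lem:improved},
\[
 \varphi_*(S)\le\frac{30j\cdot48t}{\sqrt{\theta/2}}
 \le\frac{C_3s\lambda}{\sqrt{\lambda_\ell}} .
\]
Thus $S\in\cA$, and the hypothesis is verified. We obtain $k$ disjoint members
of $\cA$. Each contains a nonempty set of the required conductance.
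\end{proof}

\section{Proof of Theorem~\ref{thm:C}}

We will put all unused vertices into one part. To control its conductance, we
round each function so that part of the boundary is paid for by unused volume.

\begin{lemma}\label{lem:shell}
Let $\lambda_1(\Omega)\le\Lambda$, where $0<\Lambda<\infty$, and let
$0<\tau\le1$. There are sets $\varnothing\ne S\subseteq T\subseteq\Omega$ with
$\vol(T)\le16\vol(S)$ and
\[
 \cut(S)\le\tau\vol(T\setminus S)+\frac{32\Lambda}\tau\vol(S).
\]
\end{lemma}

\begin{proof}
Let $f$ be a ground state. For $i\in\mathbb Z$, put $T_i=\{f>2^i\}$ and
$g_i=\min\{1,(2^{-i}f-1)_+\}$. The functions $2^ig_i$ are truncations of $f$ to
intervals with disjoint interiors, so $\sum_i4^i\En(g_i)\le\En(f)\le\Lambda$.
Put $\Sigma=\sum_i4^i\vol(T_i)$. Since $\sum_{i:2^i<z}4^i\ge z^2/3$ for $z>0$,
we have $1/3\le\Sigma<\infty$. Therefore
\[
 \sum_i4^i\bigl(\En(g_i)+\Lambda\vol(T_i)\bigr)\le4\Lambda\Sigma
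 =16\Lambda\sum_i4^i\vol(T_{i+1}).
\]
Terms with $T_i=\varnothing$ vanish on both sides. So some $i$ with
$T_i\ne\varnothing$ satisfies
\begin{equation}\label{eq:level}
 \En(g_i)+\Lambda\vol(T_i)\le16\Lambda\vol(T_{i+1}).
\end{equation}
In particular, $T_{i+1}\ne\varnothing$.

Put $T=T_i$ and $v=1-g_i$. Let $S=\{v^2<z\}$, where $z$ is uniform in $(0,1)$.
Then $T_{i+1}\subseteq S\subseteq T$ and $\Prob[x\notin S]=v(x)^2$. An edge
$xy$ with $v(x)<v(y)$ has $x\in T$, and it is cut with probability
\[
 v(y)^2-v(x)^2\le\tau v(x)^2+(1+1/\tau)(v(y)-v(x))^2 .
\]
Summing over the edges gives
$\Ex[\cut(S)-\tau\vol(T\setminus S)]\le2\En(g_i)/\tau$. Choose an outcome
satisfying this bound, and apply \eqref{eq:level}.
\end{proof}

\begin{lemma}\label{lem:partition}
If $1\le q\le k$ and $k-1+q\le n$, then
$\ppart_k\le47\sqrt{k\Lambda_{k-1+q}/q}$.
\end{lemma}

\begin{proof}
Put $\Lambda=\Lambda_{k-1+q}$, which is positive by \eqref{eq:standard}, and
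put $\tau=\sqrt{k\Lambda/q}$. Conductance is at most one, so we may assume
$\tau\le1$. Apply Lemma~\ref{lem:shell} to each of $k-1+q$ disjoint sets with
$\lambda_1\le\Lambda$. We get pairs $S_i\subseteq T_i$, with the $T_i$
disjoint, such that
\[
 \cut(S_i)\le\tau\vol(T_i\setminus S_i)+32\tau\,\frac qk\vol(S_i)\le47\tau\vol(S_i).
\]
Order the $S_i$ by increasing volume. As in~\cite{LM}, keep the smallest sets
$S_1,\dots,S_{k-1}$, and let $R$ be the complement of their union.

The set $R$ contains every $T_i\setminus S_i$. It also contains the $q$ largest
sets $S_i$, so $\sum_{i<k}\vol(S_i)\le(k/q)\vol(R)$. Hence
$\cut(R)\le\sum_{i<k}\cut(S_i)\le33\tau\vol(R)$. So $S_1,\dots,S_{k-1},R$ is
the required partition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose $q\in\{1,\dots,k\}$ to minimize $\lambda_{k-1+q}/\sqrt q$, and put
$k'=k-1+q$. Comparison with $q=1$ gives $\lambda_{k'}\le\sqrt q\,\lambda_k$.
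In particular, $k'\le n$. Put $q'=C_0^2q$.

If $q'\le k$, minimality gives $\lambda_{k-1+q'}\ge C_0\lambda_{k'}$. We then
apply Theorem~\ref{thm:A}(b) at index $k'$, with $s=q'-q$. If $q'>k$, then
$k'<2q'$, and we apply Theorem~\ref{thm:A}(a) at index $k'$. In both cases,
\[
 \Lambda_{k'}\le C\lambda_{k'}\log(q+1)\le C\sqrt q\,\log(q+1)\,\lambda_k
 \le Cq\lambda_k .
\]
Lemma~\ref{lem:partition} now gives $\ppart_k\le C\sqrt{k\lambda_k}$.
\end{proof}

\section{Sharpness}\label{sec:sharp}

The examples are standard. We check that they match the new upper bounds.

\paragraph{Theorem~\ref{thm:A}(a),(b).}
For $q\ge3$, put $\zeta=\log2/\log q$ and $\sigma=(1-\zeta)/(1+\zeta)$. The
noisy cube on $\{0,1\}^q$ has weights $w_{xy}=\zeta^{|x-y|}$, where $|x-y|$ is
Hamming distance. Its eigenvalues are $1-\sigma^j$ with multiplicity
$\binom qj$, and it satisfies $\varphi_q\ge1/2$. See~\cite[Section~4.4]{LOT}
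and the proof of~\cite[Proposition~7.1]{Li}.

For $k\ge q$, add $k-q$ isolated vertices with loops. Among any $k$ disjoint
sets, at least $q$ lie inside the cube. The resulting graph therefore satisfies
\begin{equation}\label{eq:cube}
 \lambda_k=1-\sigma\le\frac{2\log2}{\log q},\qquad
 \varphi_k\ge\frac12,\qquad
 \Lambda_k\ge\frac18\ge c\lambda_k\log q .
\end{equation}
Taking $q=k$ shows that (a) is optimal.

If $q$ exceeds an absolute constant, then $1-\sigma^{2C_0}\ge C_0(1-\sigma)$.
So condition (b) holds for every $s\ge(q+1)^{2C_0}$. For large $k$ and $s$,
take $q=\min\{k,\lfloor s^{1/(2C_0)}\rfloor-1\}$. This shows that under
condition (b), the factor $\log(1+\min\{k,s\})$ given by (a) and (b) together
has the optimal order.

\paragraph{Theorem~\ref{thm:B}.}
Fix $2\le k\le\ell$. Take an unweighted cycle of length $N\ge2\ell$ together
with $k-2$ isolated vertices with loops. Among any $k$ disjoint nonempty sets,
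two lie inside the cycle, so $\varphi_k\ge1/N$. Also $\lambda_k=\Theta(N^{-2})$ and
\[
 \lambda_\ell=1-\cos\frac{2\pi\lfloor(\ell-k+2)/2\rfloor}N
 =\Theta\bigl((\ell-k+1)^2N^{-2}\bigr).
\]
Hence $\varphi_k\sqrt{\lambda_\ell}/\lambda_k\ge c(\ell-k+1)$. This already
matches the upper bound if $k=2$ or $\ell>2^k$. In the remaining cases,
\eqref{eq:cube} with $q=k$ gives a graph with
$\varphi_k\sqrt{\lambda_\ell}/\lambda_k\ge\varphi_k/\sqrt{\lambda_k}\ge c\sqrt{\log k}$.
Taking the supremum over graphs with $n\ge\ell$ and $\lambda_k>0$, we conclude
that
\[
 \sup_G\frac{\varphi_k\sqrt{\lambda_\ell}}{\lambda_k}
 =\Theta\bigl(\sqrt{\log k}+\ell-k\bigr)
 \qquad\text{uniformly in }2\le k\le\ell .
\]

\paragraph{Theorem~\ref{thm:C}.}
We use a weighted form of the star example of~\cite{LRTV}. Take a star with
$k\ge2$ leaves and unit edge weights, and put a loop of weight $k-1$ at each
leaf. All degrees equal $k$. The eigenvalues are $0$, then $1/k$ with
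multiplicity $k-1$, then $1+1/k$. So $\lambda_k=1/k$. In a partition into $k$
nonempty parts, the part containing the center has at most one leaf. Its
conductance is at least $(k-1)/(2k)\ge1/4$. Thus
$\ppart_k\ge\frac14\sqrt{k\lambda_k}$.

\begin{thebibliography}{99}

\bibitem{AGGNT} I.~Abraham, C.~Gavoille, A.~Gupta, O.~Neiman and K.~Talwar,
\emph{Cops, robbers, and threatening skeletons: padded decomposition for
minor-free graphs}, SIAM J. Comput. 48 (2019). Theorem numbering as in
arXiv:1311.3048.

\bibitem{BLR} P.~Biswal, J.~R.~Lee and S.~Rao,
\emph{Eigenvalue bounds, spectral partitioning, and metrical deformations via
flows}, J. ACM 57 (2010).

\bibitem{CF} J.~Conroy and A.~Filtser,
\emph{How to protect yourself from threatening skeletons: optimal padded
decompositions for minor-free graphs}, STOC 2025; arXiv:2504.00278.

\bibitem{KL} T.~Korhonen and D.~Lokshtanov,
\emph{Induced-minor-free graphs: separators, subexponential algorithms, and
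improved hardness results}, SODA 2024.

\bibitem{KLLOT} T.~C.~Kwok, L.~C.~Lau, Y.~T.~Lee, S.~Oveis Gharan and L.~Trevisan,
\emph{Improved Cheeger's inequality: analysis of spectral partitioning
algorithms through higher order spectral gap}, STOC 2013; arXiv:1301.5584.

\bibitem{LOT} J.~R.~Lee, S.~Oveis Gharan and L.~Trevisan,
\emph{Multi-way spectral partitioning and higher-order Cheeger inequalities},
J. ACM 61 (2014); arXiv:1111.1055.

\bibitem{Li} Y.~Li, \emph{A sharp higher-order Cheeger inequality},
arXiv:2609.35369 (2026).

\bibitem{LM} A.~Louis and K.~Makarychev,
\emph{Approximation algorithm for sparsest $k$-partitioning}, SODA 2014;
arXiv:1306.4384.

\bibitem{LRTV} A.~Louis, P.~Raghavendra, P.~Tetali and S.~Vempala,
\emph{Many sparse cuts via higher eigenvalues}, STOC 2012.

\bibitem{MMSV} K.~Makarychev, Y.~Makarychev, L.~Shan and A.~Vijayaraghavan,
\emph{Higher-order Cheeger inequality for partitioning with buffers}, SODA 2024.

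\bibitem{Miclo} L.~Miclo, \emph{On eigenfunctions of Markov processes on trees},
Probab. Theory Related Fields 142 (2008).

\end{thebibliography}

\end{document}
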